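\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\PIP}{\mathrm{PIP}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator{\Int}{int}

\title[Finiteness of $\PIP(S^3)$ via Fine Interiors]{Homological Finiteness of Thurston's Group $\PIP(S^3)$ via Fine Interiors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

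\begin{abstract}
The homeomorphisms of $\bR^{n+1}$ that are piecewise given by matrices in $\GL_{n+1}(\bZ)$ form Thurston's piecewise integral projective group $\PIP(S^n)$, an $n$-dimensional analogue of Thompson's group $T$.

We prove that $\PIP(S^3)$ is of type $\FP_\infty$. The proof combines fans of bounded index, obtained from Fine interiors of ellipsoids, with a delooping argument and Hatcher's solution of the Smale conjecture.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background, history and results}
Piecewise integral projective (PIP for short) structures were introduced by Thurston, who met them on the boundary of Teichm\"uller space; see \cite[\S7]{CFP}. The group $\PIP(S^n)$ consists of the homeomorphisms of $\bR^{n+1}$ that agree with an element of $\GL_{n+1}(\bZ)$ on each cone of some finite rational fan. It acts on the sphere of rays. It is also the automorphism group of the free abelian lattice-ordered group on $n+1$ generators \cite{Bey}.

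Thurston observed that in dimension one the orientation preserving PIP homeomorphisms of the interval and the circle form Thompson's groups $F$ and $T$. By Brown-Geoghegan \cite{BG} and Brown \cite{Bro}, these are of type $\FP_\infty$: the trivial module $\bZ$ has a resolution by finitely generated projective modules. The question whether such finiteness properties persist in higher dimensions also goes back to Thurston.

The usual method lets the group act on a complex of subdivisions, and uses the fact that a large subdivision can be simplified in many independent places. In dimension three this fails. Large triangulations of $S^3$ need not admit any simplification of bounded size.

In this paper we answer the question for $\FP_\infty$ in dimension three by a different route.

\begin{thm}[Theorem~\ref{main}]\label{intro1}
The group $\PIP(S^3)$ is of type $\FP_\infty$.
\end{thm}

Along the way we obtain a result about compactly supported groups, which for non-compact $W$ are not finitely generated.

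\begin{thm}[Theorem~\ref{homology}]\label{intro2}
Let $W\subset S^3$ be the complement of finitely many disjoint rational polyhedral balls. The group of compactly supported, orientation preserving PIP homeomorphisms of $W$ has finitely generated integral homology in each degree.
\end{thm}

Type $\FP_\infty$ is known for several groups of piecewise projective homeomorphisms in dimension one \cite{Far}, and for Brin's higher dimensional Thompson groups \cite{Bri,FMWZ}, which act on Cantor sets. The homology of $T$ was computed by Ghys-Sergiescu \cite{GS}, using work of Greenberg \cite{Gre}. We know of no published finiteness theorem for $\PIP(S^3)$.

\subsection{Sketch of the proof}
Let $G\subset\PIP(S^3)$ be the orientation preserving subgroup. By Brown's criterion, we must fill all $k$-cycles of a given Rips complex of $G$ inside a single larger Rips complex.

We first do this near a point $x\in S^3$. An element $g\in G$ determines the piecewise quadratic form $|g^{-1}(\cdot)|^2$, and such forms make up a convex set. To a large positive definite form $q$ we attach the normal fan of the polytope
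\[
\{\ell:\ \ell(v)\le\sqrt{q(v)}-1\text{ for all }0\ne v\in\bZ^4\}.
\]
Its cones belong to a finite list that does not depend on $q$. Convexity therefore fills any cycle by a family of subdivisions with cones from this list. The vertex links in these subdivisions are unbounded. However, they are $2$-spheres, and these can be simplified in many independent places. The outcome is a filling whose steps are bounded on balls of definite size (Theorem~\ref{local}).

This local statement is used twice. It shows that the groupoid of germs of $G$ has finitely generated homology, from which three deloopings give Theorem~\ref{intro2}. It also shows that, in the lowest degree $k\ge1$ in which Brown's criterion might fail, $G$ acts trivially on the obstruction. The obstruction is then detected by the ordinary homology of $G$, and so it vanishes by Theorem~\ref{intro2}. The induction starts in degree zero with an engulfing argument.

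\subsection{Further work and related results}
We do not decide whether $\PIP(S^3)$ is finitely presented. This does not follow formally from Theorem~\ref{intro1}, by the examples of Bestvina-Brady \cite{BB}. We also prove nothing in dimension four or higher.

The polytope above is the Fine interior of an ellipsoid; for Fine interiors of polytopes see \cite{Bat}. Lemma~\ref{det} adapts the classical volume bound for Delaunay simplices \cite{DL}. The connectivity argument in Proposition~\ref{descent} is of a kind familiar from Thompson groups, cf.\ \cite{BF}. Section~\ref{sec:hom} follows the approach of Segal \cite{Seg} and McDuff \cite{McD} to the Mather-Thurston theorem \cite{Thu}. Kupers \cite{Kup} used a related delooping to prove finiteness results for diffeomorphism groups. Section~\ref{sec:gen} uses the commutator trick of Higman and Epstein \cite{Eps}.

\subsection{Outline of the paper}
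Section~\ref{sec:pip} compares PIP maps with homeomorphisms. Section~\ref{sec:fine} constructs the fans of bounded index, and Section~\ref{sec:local} deduces the local filling theorem. Theorem~\ref{intro2} is proved in Section~\ref{sec:hom}. Sections~\ref{sec:gen} and~\ref{sec:fin} contain the base and the step of the induction that proves Theorem~\ref{intro1}.

\subsection{Notation and conventions}
The following will be in force throughout.
\begin{itemize}
\item[--] Subsets of $S^3$ are identified with cones in $\bR^4$. The open ball of the round metric is $B(y,r)$.
\item[--] A \emph{rational ball} is a finite union of rational cones forming a closed PL $3$-ball. A \emph{punctured sphere} is the complement in $S^3$ of finitely many disjoint rational balls, possibly none. An \emph{open ball} is the interior of a rational ball.
\item[--] $G$ is the orientation preserving subgroup of $\PIP(S^3)$. For $A\subset S^3$, the subgroup $G(A)$ consists of the elements whose closed support lies in $A$.
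\item[--] A \emph{stage} in an open set $W$ is a pair $(L,F)$, where $L\subset W$ is compact and $F\subset G(L)$ is finite, symmetric and contains $1$. The Rips complex $E(L,F)$ is the flag complex on $G(L)$ in which $g,g'$ are adjacent if $g^{-1}g'\in F$.
\item[--] A directed system of abelian groups is \emph{essentially zero} if each term maps to zero in some later term.
\item[--] Homology has integer coefficients, and $\hq$ denotes the Borel construction.
\end{itemize}

\section{Piecewise Integral Projective Maps}\label{sec:pip}

This section records that PIP maps in dimension three are as flexible as homeomorphisms.

A \emph{rational complex} is a finite collection of strictly convex rational cones, glued along faces by lattice isomorphisms. Topological words refer to its space of rays. A homeomorphism of rational complexes is \emph{PIP} if it is linear on the cones of some rational subdivision and bijective on lattice points.

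\begin{lem}[Alexander trick]\label{alex}
Let two rational complexes be PL balls of the same dimension. Every PIP homeomorphism between their boundaries extends to a PIP homeomorphism of the balls.
\end{lem}

\begin{proof}
Each ball has a unimodular triangulation. By \cite{Ale}, it is connected to a simplex by stellar subdivisions and their inverses. Each such move is realized by a PIP homeomorphism, which sends the new vertex to the sum of the generators of the subdivided face. So both balls are PIP homeomorphic to a unimodular simplex. After one more stellar subdivision, this is the join of a ray with its boundary, and we extend the boundary map by the identity on that ray.
\end{proof}

Consider a simplicial isomorphism of rational triangulations that is PIP on a subcomplex. By induction over skeleta, Lemma~\ref{alex} replaces it by a PIP homeomorphism that has the same effect on the set of simplices and is unchanged on the subcomplex.

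\begin{lem}[Approximation]\label{approx}
Let $\varphi$ be an orientation preserving homeomorphism of $S^3$ with support in an open set $W$. Suppose it is PIP near a closed set $C$. Then $\varphi$ is a uniform limit of elements of $G(W)$ that agree with it near $C$.
\end{lem}

\begin{proof}
Add $S^3\smallsetminus W$ to $C$. By the relative approximation theorem of Moise and Bing \cite{Moi}, we may assume that $\varphi$ is simplicial for fine triangulations, without changing it on a rational polyhedral neighbourhood of $C$. Move the remaining vertices slightly so that both triangulations become rational, and apply the preceding remark.
\end{proof}

Let $G_0(W)\subset G(W)$ consist of the elements that are isotopic to the identity with compact support in $W$.

\begin{cor}\label{flex}
Let $W\subset S^3$ be open.
\begin{enumerate}
\item Suppose $W$ is connected. An orientation preserving PIP embedding into $W$, defined near a rational ball $N\subset W$, agrees near $N$ with an element of $G(W)$.
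\item Given an open cover of $W$, the group $G_0(W)$ is generated by elements supported in balls that lie in members of the cover. If $W$ is a punctured sphere, then $G(W)/G_0(W)$ is generated by twists about the boundary spheres, which can be supported off any given compact set.
\item Let $U\subset W$ be open. Suppose that for all compact $C\subset U$ and $C'\subset W$, some compactly supported isotopy of $W$ fixes a neighbourhood of $C$ and carries $C'$ into $U$. Then $H_*(G(U))\to H_*(G(W))$ is an isomorphism.
\end{enumerate}
\end{cor}

\begin{proof}
(1) follows from the disc theorem and Lemma~\ref{approx}.

For (2), fragment $g\in G_0(W)$ as a homeomorphism by \cite{EK} and approximate the factors. This reduces us to the case where $g$ is very close to the identity. Cover its support by finitely many small compact sets. By \cite[Theorem 5.1]{EK}, a small homeomorphism supported near the next set makes $g$ the identity near that set, and keeps it so near the earlier ones. Lemma~\ref{approx} makes each correction PIP. The second assertion is the classical description of the mapping classes of a punctured sphere.

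For (3), Lemma~\ref{approx} conjugates any finite subset of $G(W)$ into $G(U)$, by an element commuting with a given finite subset of $G(U)$. This gives injectivity. It also gives surjectivity, since inner automorphisms act trivially on homology.
\end{proof}

The hypothesis of (3) holds for any inclusion of open balls.

\section{Fine Interiors of Ellipsoids}\label{sec:fine}

Here we turn convex families of quadratic forms into families of subdivisions with finitely many types of cones.

\subsection{The fan of a quadratic form}
Let $q$ be a positive definite real quadratic form on a lattice $\Lambda$. Write $|\cdot|$ for its norm and for the dual norm, and assume $|v|>1$ for $0\ne v\in\Lambda$. Put
\[
P(q)=\{\ell\in\Lambda_\bR^*:\ |v|-\ell(v)\ge1\text{ for all }0\ne v\in\Lambda\}.
\]
A vector $v$ for which equality holds is \emph{active} at $\ell$. It is necessarily primitive.

We have $|\ell|<1$ on $P(q)$. Indeed, write $\ell=|\ell|\langle e,\cdot\rangle$ with $|e|=1$. Minkowski's theorem gives $0\ne v=se+u\in\Lambda$ with $s\ge0$, $u\perp e$ and $|u|<1$. If $|\ell|\ge1$, then $|v|-\ell(v)\le|u|<1$.

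By compactness, $|\ell|$ is bounded away from $1$ as $q$ ranges over a compact set. So only finitely many of the inequalities matter, and $P(q)$ is a polytope with $0$ in its interior. Let $\cD(q)$ be its normal fan. Each maximal cone is generated by the vectors active at a vertex, which we call its \emph{marks}.

For $\ell\in P(q)$ consider the strictly convex quadratic polynomial
\[
Q(y)=q(y)-(1+\ell(y))^2.
\]
It is non-negative on $\Lambda\smallsetminus\{0\}$, vanishes at active vectors, and has $Q(0)=-1$.

\begin{lem}\label{det}
If $\Lambda=\bZ^4$, any four vectors active at $\ell$ have determinant at most $24$ in absolute value.
\end{lem}

\begin{proof}
Let $v_1,\dots,v_4$ be active and independent, and let $S$ be the convex hull of these vectors and $0$. Take $d\in\Lambda$ different from $0$ and all $\pm v_i$. The non-constant affine function $Q(y)-Q(y-d)$ is $\le0$ at the vertices of $S$ and $\ge0$ at those of $S+d$. So $S$ and $S+d$ have disjoint interiors. The same is clear for $d=\pm v_i$. Thus the lattice translates of $S$ form a packing, and $S$ has volume at most $1$.
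\end{proof}

\begin{lem}\label{depth}
Let $q_0$ range over a compact set of positive definite forms on $\Lambda$. As $R\to\infty$, we have $R^2(1-|\ell|^2)\to\infty$, uniformly for $q=R^2q_0$ and $\ell\in P(q)$.
\end{lem}

\begin{proof}
We use induction on the rank. In rank one, $1-|\ell|\ge1/|v|$ for a generator $v$, which suffices.

In higher rank, put $\delta=1-|\ell|^2$ and suppose $\delta=O(R^{-2})$ along a sequence. The ellipsoid $\{Q\le0\}$ has only one interior lattice point, so it contains a half-size copy of itself with none. By the flatness theorem \cite{KL}, it has width at most $w$ with respect to some primitive $f\in\Lambda^*$, where $w$ depends only on the rank.

Let $\ell'$ be the restriction of $\ell$ to $\ker f$, and put $\delta'=1-|\ell'|^2\ge\delta$. The minimum of $Q$ is $-1/\delta$. The form dual to $q-\ell^2$ takes the value $|f|^2+\langle f,\ell\rangle^2/\delta=|f|^2\delta'/\delta$ at $f$. So the width is
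\[
2|f|\sqrt{\delta'}/\delta\le w .
\]
Since $\delta'\ge\delta$, we get $|f|=O(R^{-1})$. Hence $f$ is bounded for $q_0$, and we may assume it is constant. Then $|f|$ is comparable to $R^{-1}$, and the same inequality gives $\delta'=O(R^{-2})$. As $\ell'\in P(q|_{\ker f})$, this contradicts the induction hypothesis.
\end{proof}

\begin{lem}\label{walls}
Fix $0\ne f\in\Lambda^*$ and a compact set of forms $q_0$. For all large $R$, the function $f$ does not change sign on any cone of $\cD(R^2q_0)$.
\end{lem}

\begin{proof}
Suppose $f$ has opposite signs on two vectors active at $\ell$. Decompose each orthogonally as $v'+v''$ with $v'\in\ker f$. For one of them $\ell(v'')\le0$. With $\ell'=\ell|_{\ker f}$, the Cauchy-Schwarz inequality gives for this vector
\[
1=|v|-\ell(v)\ge\sqrt{|v'|^2+|v''|^2}-|\ell'||v'|\ge\sqrt{1-|\ell'|^2}\;|v''|.
\]
Since $|v''|=|f(v)|/|f|\ge1/|f|$, we obtain $1-|\ell'|^2\le|f|^2=O(R^{-2})$. This contradicts Lemma~\ref{depth} for $\ker f$.
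\end{proof}

\subsection{Meshes}
Let $M\subset S^3$ be a compact connected rational polyhedral $3$-manifold.

\begin{defi}[Mesh]
A marked cone is a strictly convex $4$-dimensional cone together with a finite generating set of primitive vectors in $\bZ^4$, its marks, any four of which have determinant at most $24$ in absolute value. A cell is a PIP embedding of a marked cone into $M$, up to isomorphism of marked cones. Its faces inherit linear structures and marks.

A mesh is a finite set of cells such that the relative interiors of their faces partition $M$. Here two faces are identified only if their linear structures and marks agree. A mesh $T'$ refines $T$ if each cell of $T'$ is a linear subcone of a cell of $T$, marked by some of its marks.
\end{defi}

There are finitely many marked cones up to isomorphism. Two cells of a mesh may share several faces. We call the rays of a cell its vertices, and its faces of codimension one its facets.

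Let $\Sigma$ be a rational triangulation of $M$, and let $q$ be a continuous function that restricts to a positive definite form $q_\sigma$ on each maximal cone $\sigma$. We say that $q$ \emph{resolves} $\Sigma$ if each $\sigma$ is a union of cones of $\cD(q_\sigma)$.

In that case, consider a face $\tau$ of $\sigma$. On $\tau$, the support function of $P(q_\sigma)$ is the largest convex homogeneous function that is at most $\sqrt q-1$ at the non-zero lattice points of $\tau$. So the induced marked subdivision of $\tau$ depends only on $q|_\tau$. By Lemma~\ref{det}, the fans $\cD(q_\sigma)|_\sigma$ glue to a mesh $\cD(\Sigma,q)$. This mesh is unchanged if $\Sigma$ is replaced by a linear subdivision that $q$ also resolves.

\begin{prop}\label{family}
Let $(L,F)$ be a stage in $\Int M$. There is a finite set $\cL$ of meshes with the following property. For every finite subcomplex $Z\subset E(L,F)$, there are a triangulation $Y$ of the cone over $Z$, subdividing $Z$, and meshes $\cD_\rho$ indexed by the simplices of $Y$, such that:
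\begin{enumerate}
\item if $\rho'$ is a face of $\rho$, then $\cD_\rho$ refines $\cD_{\rho'}$;
\item if $\rho$ lies in a simplex of $Z$ having $g$ as a vertex, then $g^{-1}\cD_\rho\in\cL$;
\item no cell of $\cD_\rho$ meets both $L$ and $\partial M$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $q_1$ be the standard form and put $q_g=q_1\circ g^{-1}$. Extend $g\mapsto q_g$ linearly over the simplices of $Z$ to a family $q_z$.

Choose a triangulation $\Sigma$ of $M$ on whose cones all elements of $F$ are linear, with no cone meeting both $L$ and $\partial M$. Let $\Sigma'$ be a common subdivision of the $f\Sigma$, $f\in F$. By Lemma~\ref{walls} there is $R_0$ such that $R^2q$ resolves $\Sigma$ and $\Sigma'$ whenever $R\ge R_0$ and $q$ is a convex combination of the $q_f$. Let $\cL$ consist of the meshes $\cD(\Sigma,R_0^2q)$ for these $q$. It is finite, since the possible marks form a finite set.

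For $R\ge R_0$ and $z$ in a simplex with vertex $g$, set
\[
\cD(z,R)=g\,\cD(\Sigma,R^2q_z\circ g).
\]
Comparison with $\Sigma'$ shows that this does not depend on $g$.

Now choose a subdivision $\Sigma_Z$ of $\Sigma$ such that, for every vertex $g$ of $Z$, the map $g^{-1}$ sends each of its cones linearly into a cone of $\Sigma$. Choose $R_1>R_0$ so that all the functions $R_1^2((1-t)q_z+tq_1)$, $0\le t\le1$, resolve $\Sigma_Z$. The resulting meshes equal $\cD(z,R_1)$ at $t=0$ and are independent of $z$ at $t=1$. Together with the $\cD(z,R)$ for $R_0\le R\le R_1$, they form a family parametrized by the cone over $Z$, which satisfies (2) and (3).

The family takes finitely many values, each on a semialgebraic set. Choose $Y$ so that the family is constant on open simplices. Being active is a closed condition on $(q,\ell)$, so the meshes near a given parameter refine the mesh at that parameter. This gives (1).
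\end{proof}

\section{Local Fillings}\label{sec:local}

We now modify the meshes of Proposition~\ref{family} so that they have bounded size near a given point $x\in\Int M$. No constant in this section depends on $x$.

\subsection{Complexes of modifications}
For a mesh $\cD$, let $K_\cD$ be the cell that contains $x+te_1+t^2e_2+t^3e_3+t^4e_4$ for all small $t>0$. Then $x\in K_\cD$, and $K_{\cD'}\subset K_\cD$ when $\cD'$ refines $\cD$. We only consider $\cD$ with $K_\cD\subset\Int M$.

The marks of a cell that occur in some linear relation span a face, its \emph{core}. The cell is an iterated pyramid over its core.

\begin{defi}[Modification]
A modification of $\cD$ is a mesh $T$ containing $K_\cD$, such that the core of each cell of $T$ is a face of a cell of $\cD$. We write $\|T\|$ for the number of cells of $T$ that meet $K_\cD$.
\end{defi}

Suppose $\cD'$ refines $\cD$. Subdividing each core as in $\cD'$ and taking pyramids turns a modification of $\cD$ into one of $\cD'$, its \emph{pushforward}. Pushforwards compose, send $\cD$ to $\cD'$, and increase $\|T\|$ by at most a universal factor.

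The \emph{type} of a pair of cells is the isomorphism class of the two marked cones together with the PIP identification along the closure of the intersection of their interiors. There are countably many types, and we enumerate them once and for all.

Given a finite set $S$ of meshes, remove from $M$ the closed facets common to all members of $S$. The components of what remains are the \emph{islands} of $S$. The interior of each cell of each member lies in one island.

\begin{defi}[Admissibility]
The set $S$ is $c$-admissible if each island contains at most $c$ distinct cells of members of $S$, and every pair of cells of members of $S$ has one of the first $c$ types. The $c$-admissible sets of modifications of $\cD$ are the simplices of a complex $\cR_\cD(c)$.
\end{defi}

Pushforward is a simplicial map $\cR_\cD(c)\to\cR_{\cD'}(c')$, where $c'$ depends only on $c$.

Let $T,T'$ belong to a simplex $S$. Take the cells of $T'$ on some islands of $\{T,T'\}$, and those of $T$ on the others. The result is again a modification, which we call a \emph{mixture}. Adding it to $S$ changes neither the set of cells nor the common facets. So $S$ remains a simplex when mixtures are added.

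\subsection{Simplifying a vertex link}
The link of a vertex $v\in\Int M$ of $T$ is a regular decomposition of a $2$-sphere into polygons, each with a bounded number $p\ge3$ of sides. Let $\deg_Tv$ be the sum of $p-2$ over these polygons. It is additive over cells and bounds the number of cells at $v$. It equals $2V-4$, where $V$ is the number of vertices of the link.

\begin{lem}\label{simplify}
There is $c_0$ with the following property. For every $s$, if $\deg_Tv$ is large enough in terms of $s$, then $T$ contains $s$ disjoint sets of cells at $v$, each of which can be replaced by other cells with the same union so as to lower $\deg v$. The new mesh and $T$ form a $c_0$-admissible pair. The core of each new cell is a face of the core of an old one.
\end{lem}

\begin{proof}
If the link has $e$ edges, Euler's formula gives $V\ge e/3$. So at least $e/6$ of its vertices have valence at most $11$. A definite proportion of these can be chosen with no two on a common polygon.

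In the dual graph, contract the star of each chosen vertex to a distinguished node. The resulting graph is connected, has bounded valence, and a definite proportion of its nodes are distinguished. If a distinguished node is at distance greater than $2r$ from all the others, its $r$-ball has at least $r$ nodes and is disjoint from their $r$-balls. So for a universal $r$, at least half of the distinguished nodes are within $2r$ of another one.

Join each such node to a nearest other one by a shortest path. Gluing the two stars and the polygons of the path along the edges it crosses gives an abstract disc $D$ of bounded size, with exactly two interior vertices. Each such disc shares polygons with boundedly many others. So we can select $s$ of them with no polygon in common.

Fix one disc $D$. Glue the corresponding cells along the facets corresponding to the interior edges of $D$. We get an abstract PL ball $\widetilde D$, which is a cone with apex $v$ over a disc. Its interior embeds in $M$ and misses the image of its boundary. Write $\partial\widetilde D=B_1\cup B_2$, where $B_1$ is the union of the facets containing $v$. With two new basis vectors $w,w'$, form the ball
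\[
(w*B_1)\ \cup\ w'*\bigl(B_2\cup(w*\partial B_1)\bigr).
\]
It has the same boundary as $\widetilde D$. Its maximal cones are iterated unimodular pyramids over old faces, so they are marked cones with cores as claimed.

Identify this ball with $\widetilde D$ by Lemma~\ref{alex}. Each new cell embeds in $M$, because it meets $\partial\widetilde D$ in a single closed face. We obtain a mesh in which the link of $v$ has one vertex fewer. There are finitely many isomorphism classes of $\widetilde D$, and fixing one identification for each gives $c_0$.
\end{proof}

\begin{prop}\label{descent}
Given $m$, $D$ and $c\ge c_0$, there is $D'$ with the following property. Every $\cR_\cD(c)$ has a full subcomplex $\cR^\flat$ such that the pair $(\cR_\cD(c),\cR^\flat)$ is $m$-connected, and
\[
\|T\|\le D\ \Longrightarrow\ T\in\cR^\flat\ \Longrightarrow\ \|T\|\le D'.
\]
\end{prop}

\begin{proof}
Let $v_1,\dots,v_r$ be the vertices of $K_\cD$. The number $r$ is bounded, and every cell meeting $K_\cD$ contains one of them. For constants $D_1,D_2,\dots$, let $\cR_i$ be the full subcomplex defined by $\deg v_j\le D_j$ for $j\le i$. We show that $(\cR_{i-1},\cR_i)$ is $m$-connected if $D_i$ is large in terms of $m,c,D_1,\dots,D_{i-1}$. Taking all $D_i$ large compared with $D$ as well, we may then set $\cR^\flat=\cR_r$.

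Enumerate all cells as $\alpha_1,\alpha_2,\dots$. Order meshes lexicographically by
\[
\Bigl(\deg_Tv_i,\ \sum_{\alpha_j\in T}2^j\Bigr).
\]
This is a well-ordering, given by a function that is additive over cells. We build $\cR_{i-1}$ from $\cR_i$ by adding vertices in this order. So it suffices to show that the descending link $\Omega$ in $\cR_{i-1}$ of any $T$ with $\deg_Tv_i>D_i$ is $m$-connected.

Let $T'$ be a vertex of $\Omega$. At most $D_1+\dots+D_{i-1}$ islands of $\{T,T'\}$ contain a cell at one of $v_1,\dots,v_{i-1}$. Treat these together as one block, and each other island as a block of its own. By additivity, switching from $T$ to $T'$ on some single block gives a mixture $\mu(T')<T$. It lies in $\cR_{i-1}$, since its degrees at $v_1,\dots,v_{i-1}$ are those of $T$ or those of $T'$. It omits at most $b=c(1+D_1+\dots+D_{i-1})$ cells of $T$.

The map $\mu$ is contiguous to the identity of $\Omega$. Its image lies in the full subcomplex $\Omega_0$ of meshes that omit at most $b$ cells of $T$. It remains to contract the $m$-skeleton of $\Omega_0$ inside $\Omega$.

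For large $D_i$, Lemma~\ref{simplify} gives more than $(m+1)b$ disjoint replacements at $v_i$ that avoid $K_\cD$ and all cells at $v_1,\dots,v_{i-1}$. Performing them one at a time gives the vertices of a simplex $J$ of $\Omega$. For a simplex $\tau$ of $\Omega_0$ of dimension at most $m$, let $J(\tau)\subset J$ consist of the replacements whose old cells belong to every member of $\tau$. Then $J(\tau)\ne\emptyset$, and $\tau\cup J(\tau)$ is a simplex of $\Omega$. The subcomplexes
\[
\bigcup_{\tau'\subset\tau}\bigl(\tau'\cup J(\tau')\bigr)\quad\supset\quad\bigcup_{\tau'\subset\tau}J(\tau')
\]
are both cones, with any vertex of $J(\tau)$ as apex. By the carrier lemma, the inclusion of the $m$-skeleton of $\Omega_0$ is homotopic to a map into the simplex $J$.
\end{proof}

\subsection{Filling near a point}
Let $F'\subset G(M)$ be finite and symmetric, and let $\varepsilon>0$. We call $g,g'\in G(M)$ \emph{close at $x$} if $g^{-1}g'$ agrees on $B(g'^{-1}x,\varepsilon)$ with an element of $F'$, and likewise with $g,g'$ interchanged. Let $E_x(M,F',\varepsilon)$ be the flag complex of this relation. By uniform continuity, elements joined by a path of bounded length are close at $x$ for suitable new constants.

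\begin{thm}\label{local}
Let $(L,F)$ be a stage in $\Int M$ and let $k\ge0$. There are $F'\supset F$ and $\varepsilon>0$ such that, for every $x\in L$, every finite subcomplex $Z\subset E(L,F)$ of dimension at most $k$ is null-homotopic in $E_x(M,F',\varepsilon)$.
\end{thm}

\begin{proof}
Take $Y$ and $\cD_\rho$ from Proposition~\ref{family}. Apply Proposition~\ref{descent} with $m=k+1$, choosing the constants by induction on $\dim\rho$. We obtain $(k+1)$-connected pairs $(\cR_\rho,\cR^\flat_\rho)$, with $\cR_\rho=\cR_{\cD_\rho}(c_{\dim\rho})$, such that pushforward from a face of $\rho$ to $\rho$ is a map of pairs. Since $\cL$ is finite, we may also require $\cD_\rho\in\cR_\rho^\flat$ for $\rho\subset Z$. The constants do not depend on $Z$.

We construct maps $s_\rho\colon\rho\to\cR^\flat_\rho$, together with homotopies in $\cR_\rho$ to the constant map at $\cD_\rho$, all compatible with pushforward on faces. Over $Z$ we take everything constant. For any other $\rho$, the data on $\partial\rho$ define a map of a disc of dimension $\dim\rho$ to $\cR_\rho$, with boundary in $\cR^\flat_\rho$. Compressing this disc into $\cR^\flat_\rho$ extends the data over $\rho$.

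Next we pass from meshes to group elements. Let $T\in\cR^\flat_\rho$ and $K=K_{\cD_\rho}$, and let $P$ be the union of the cells of $T$ that meet $K$. There are finitely many isomorphism classes of oriented pairs $(P,K)$. For each, fix a model in $\Int M$. By Corollary~\ref{flex}(1), some $g_T\in G(M)$ agrees near the model of $K$ with an isomorphism from the model to $(P,K)$.

Suppose that $T'$ is adjacent to $T$ in $\cR^\flat_\rho$, or is a pushforward of $T$, with distinguished cell $K'\subset K$. The germ of $g_T^{-1}g_{T'}$ along the model of $K'$ is determined by the relative positions of boundedly many pairs of cells, each taken from a finite list. So it belongs to a finite set of germs, and by Corollary~\ref{flex}(1) each of them extends to an element of $G(M)$. As $x\in K'$, the elements $g_T$ and $g_{T'}$ are close at $x$, with uniform constants. (To have a uniform radius, we require $g_T$ to agree with the isomorphism on a fixed ball neighbourhood of $K$ in each model.) In the same way, Proposition~\ref{family}(2) shows that $g_{\cD_\rho}$ is close to $g$ whenever $\rho$ lies in a simplex of $Z$ with vertex $g$.

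For $y$ in the interior of $\rho$, pick a vertex $T$ of the smallest simplex containing $s_\rho(y)$, and set $g(y)=g_T$. If $y'$ is sufficiently near $y$, then the smallest simplex containing the image of $y'$ has the pushforward of $T$ as a vertex. So $g(y')$ is at most two steps from $g(y)$. After enlarging the constants, $y\mapsto g(y)$ is therefore a simplicial map from a fine subdivision of $Y$ to $E_x(M,F',\varepsilon)$.

Finally, the vertices of a simplex $\tau\subset Z$ and the elements $g(y)$, $y\in\tau$, together span a simplex. So the restriction of our map to $Z$ is homotopic to the inclusion. As $Y$ is a cone, the theorem follows.
\end{proof}

\section{Finite Generation of Homology}\label{sec:hom}

The aim of this section is Theorem~\ref{intro2}. We relate $G(W)$ to monoids of germs along discs, arcs and points.

\subsection{Monoids of germs}
Let $B$ be an open ball and $1\le j\le3$. A \emph{handle of codimension $j$} is a rational regular neighbourhood $N\subset\overline B$ of an unknotted, properly embedded $(3-j)$-disc, its \emph{axis}. Let $\cC_j$ be the monoid of germs along $N$ of the elements $g\in G(B)$ with $g(N)\subset N$. Let $X_j$ be its classifying space. By Section~\ref{sec:pip}, these do not depend on the choice of $(B,N)$.

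More generally, let $W$ be the interior of a compact connected rational $3$-manifold, and let $N$ be a handle properly embedded in $\overline W$, with regular neighbourhood $\overline B$. The set $G(W)/G(W\smallsetminus N)$ of germs along $N$ carries commuting actions of $G(W)$ and $\cC_j$. Put
\[
\cO(W)=\bigl(G(W)/G(W\smallsetminus N)\bigr)\hq\cC_j .
\]

\begin{lem}\label{fibration}
The map from $BG(W\smallsetminus N)$ to the homotopy fibre of $\cO(W)\hq G(W)\to X_j$ is a homology isomorphism.
\end{lem}

\begin{proof}
Forming the quotient by $G(W)$ first exhibits the total space as the Borel construction for an action of $\cC_j$ on a model of $BG(W\smallsetminus N)$. Up to conjugation, the germ of $g$ acts by the inclusion $G(W\smallsetminus N)\subset G(W\smallsetminus gN)$.

The image under $g$ of the axis is unknotted in $B$, hence in $N$. So $N$ and $gN$ are both regular neighbourhoods of it. Comparing both complements with the complement of this image, Corollary~\ref{flex}(3) shows that $\cC_j$ acts by homology isomorphisms. For such an action, the inclusion of the fibre into the homotopy fibre is a homology isomorphism \cite[Proposition 2]{MS}.
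\end{proof}

For $j=0,1,2$, let $V_j\subset B$ be the complement of a handle of codimension $j+1$, so that $V_j\cong S^j\times\bR^{3-j}$. For $j=1,2$, the manifold $V_j$ has a handle of codimension $j$ whose axis is a fibre over $S^j$ and whose complement is an open ball.

\begin{lem}\label{handles}
For $j=3$ there is an equivariant weak equivalence, through a zigzag, between $\cO(W)$ and $W$. The space $\cO(B)$ is contractible for every $j$. For the handles just described, $\cO(V_1)$ is contractible and $\cO(V_2)\simeq\Omega SO(3)$.
\end{lem}

\begin{proof}
The space $\cO(W)$ is the nerve of a preordered set. We use the following form of the Seifert-van Kampen theorem \cite[Theorem A.3.1]{Lur}. Suppose open subsets of a space are indexed by a preordered set, and the indices of those containing any given point form a cofiltered set. Then the space is weakly equivalent to the homotopy colimit of the subsets.

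For $j=3$, apply this to the subsets $g(\Int N)\subset W$.

For $j=1,2$, consider the space of smooth, normally framed embeddings of the axis in $\overline W$ with the standard boundary values. To the germ of $g$ attach the open set of embeddings that lie in the relative interior of $gN$ and are isotopic there to the image of the framed axis. Their union is a union of components. Thin tubular neighbourhoods and Lemma~\ref{approx} verify the cofiltering condition.

By Hatcher \cite[Appendix]{Hat}, the groups of diffeomorphisms relative to the boundary of $D^3$ and $S^1\times D^2$ are contractible, and that of $S^2\times[0,1]$ is equivalent to $\Omega SO(3)$. Isotopy extension shows that each of our open sets is contractible, and that their union has the stated homotopy type.
\end{proof}

Put $A=BG(B)$. Lemma~\ref{handles} turns the map of Lemma~\ref{fibration} for $W=B$ into a map $A\to X_j$.

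\begin{lem}\label{null}
The space $X_j$ is simply connected, and $A\to X_j$ is null-homotopic.
\end{lem}

\begin{proof}
The homotopy fibre is connected, so $G(B)$ surjects onto $\pi_1X_j$. Let $B'\subset B\smallsetminus N$ be an open ball. The map is trivial on $BG(B')$, and every element of $G(B)$ is conjugate into $G(B')$. Hence $\pi_1X_j=1$. As $BG(B')\to A$ is a homology isomorphism, there is no obstruction to extending the null-homotopy over $A$.
\end{proof}

\subsection{Germs at a point}

\begin{prop}\label{X3}
The homology groups of $X_3$ are finitely generated.
\end{prop}

\begin{proof}
Let $\Gamma$ be the \'etale groupoid of germs of elements of $G$. We work with $\Gamma$-equivariant sheaves on $S^3$. For a space $U$ \'etale over $S^3$, let $\langle U\rangle$ be the equivariant sheaf of sets it freely generates. For a constant sheaf $\Pi$ we have $\operatorname{Ext}^*(\bZ\langle U\rangle,\Pi)=H^*(U;\Pi)$.

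The monoid $\cC_3$ acts on $\langle\Int N\rangle$. The stalk of this sheaf at $x$ consists of the germs carrying $x$ into $\Int N$. Its action category is cofiltered, because $N$ is PIP homeomorphic to arbitrarily small balls around $x$. So the bar complex of the action resolves $\bZ$. Since $\Int N$ is contractible,
\[
\operatorname{Ext}^i(\bZ,\Pi)=H^i(X_3;\Pi).
\]

For a stage $(S^3,F)$, let $\cK^F$ be the simplicial sheaf whose $m$-simplices at $x$ are the tuples $(\gamma_0,\dots,\gamma_m)$ of germs at $x$ such that every $\gamma_a\gamma_b^{-1}$ is a germ of an element of $F$. Normalizing $\gamma_0=1$ shows that $\cK^F_m=\langle U_m\rangle$. The space $U_m$ has a finite open cover in which every intersection is homeomorphic to the complement of a polyhedron in $S^3$. Hence $\operatorname{Ext}^i(\bZ\cK^F,\Pi)$ commutes with direct limits in $\Pi$.

A germ $\gamma$ at $x$ has a canonical extension to an element of $G$, namely its directional derivative
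\[
D\gamma(v)=\lim_{t\downarrow0}\bigl(\gamma(x+tv)-\gamma(x)\bigr)/t.
\]
This respects composition, and the germs of elements of $F$ have only finitely many derivatives. Call this finite set $F_1$. Then $\gamma\mapsto(D\gamma)^{-1}$ maps the stalk $\cK^F_x$ into $E(S^3,F_1)$. Conversely, taking the germ of $g^{-1}$ at $x$ maps $E_x(S^3,F',\varepsilon)$ to $\cK^{F'}_x$, and the composite is the inclusion. By Theorem~\ref{local}, the reduced homology sheaves of the $\cK^F$ form an essentially zero system in each degree.

Fix $i$. By the hypercohomology spectral sequence, a composite of sufficiently many transition maps is zero on $\operatorname{Ext}^{\le i}(-,\Pi)$ of the augmented complexes, for all $\Pi$. So for large $F$, the map
\[
H^i(X_3;\Pi)\longrightarrow\operatorname{Ext}^i(\bZ\cK^F,\Pi)
\]
is injective for all $\Pi$.

Now let $\Pi$ run through the quotients of $H_i(X_3)$ by its finitely generated subgroups. The direct limit is zero. So a cohomology class that induces the identity of $H_i(X_3)$ vanishes in one of these quotients, and that quotient is zero.
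\end{proof}

\subsection{Delooping}

\begin{thm}\label{homology}
For every punctured sphere $W$, the homology groups of $G(W)$ are finitely generated.
\end{thm}

\begin{proof}
Write $Y^\wedge$ for the Bousfield-Kan $\bZ$-completion \cite{BK}. It turns homology isomorphisms into equivalences, preserves finite products, and fixes nilpotent spaces. It preserves fibrations of connected spaces in which the fundamental group of the base acts trivially on the homology of the fibre. The map $H_*(Y)\to H_*(Y^\wedge)$ is split injective.

By Lemmas~\ref{fibration} and~\ref{null}, there is a homology isomorphism $BG(V_j)\to A\times\Omega X_{j+1}$ over $A$. So for $j=0,1,2$,
\begin{equation}\label{loop}
\operatorname{fib}\bigl(BG(V_j)^\wedge\to A^\wedge\bigr)\simeq\Omega X_{j+1}.
\end{equation}
For $j=1,2$ put $Y_j=\cO(V_j)\hq G(V_j)$. The complement of the handle in $V_j$ is an open ball. By Lemma~\ref{fibration} and Corollary~\ref{flex}(3), the map $Y_j\to A\times X_j$ is a homology isomorphism on homotopy fibres over $X_j$, and so it is a homology isomorphism. Hence
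\begin{equation}\label{noloop}
\operatorname{fib}\bigl(Y_j^\wedge\to A^\wedge\bigr)\simeq X_j .
\end{equation}

We claim that the fibre of $Y_j^\wedge\to BG(V_j)^\wedge$ has finitely generated homotopy groups. For $j=1$ the map is an equivalence. For $j=2$, the group $G_0(V_2)$ has index two and $Y_2$ fibres over $BG_0(V_2)$, with fibre a component of $\Omega SO(3)$. An element supported in a ball has a conjugate whose support misses any given finite set of handles. As $\Omega SO(3)$ has finitely generated homology groups, Corollary~\ref{flex}(2) shows that $G_0(V_2)$ acts trivially on them. The sphere twist acts trivially on $H_*(G_0(V_2))$, since it can be supported off any compact set. So completion preserves both this fibration and $BG_0(V_2)\to BG(V_2)\to B\bZ/2$. The claim follows.

The space $X_3$ is simply connected with finitely generated homology groups, so its homotopy groups are finitely generated. By \eqref{loop}, \eqref{noloop} and the claim, the same holds for $X_2$, and then for $X_1$.

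The set $V_0$ consists of two balls. So \eqref{loop} for $j=0$ describes the fibre of a map $A^\wedge\times A^\wedge\to A^\wedge$ that is an equivalence on each factor. Thus $A^\wedge$ is an $H$-space, and $\pi_iA^\wedge\cong\pi_i\Omega X_1$. Therefore $A^\wedge$ has finitely generated homology groups, and so does $A$. This proves the theorem for an open ball.

In general, use Lemma~\ref{fibration} with $j=3$. It gives a map $W\hq G(W)\to X_3$ whose fibre has the homology of $G(W\smallsetminus N)$. For $W=S^3$, the base and fibre have finitely generated homology groups. So does the total space, and then so does $G$, by the Gysin sequence. If the theorem holds for $W$, then the total space has finitely generated homology groups, because $G(W)$ acts trivially on $H_*(W)$. As the base is simply connected, the theorem follows for $W\smallsetminus N$.
\end{proof}

\section{Generators with Controlled Support}\label{sec:gen}

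For a punctured sphere $W$, consider the statement
\[
\mathrm{P}_k(W):\quad\text{the system }\widetilde H_k(E(L,F))\text{ over the stages in }W\text{ is essentially zero.}
\]
This section treats $k=0$.

\begin{prop}\label{P0}
For every compact subset $L$ of a punctured sphere $W$, the group $G(L)$ lies in a finitely generated subgroup of $G(W)$. That is, $\mathrm P_0(W)$ holds.
\end{prop}

\begin{proof}
Apply Corollary~\ref{flex}(2) to a relatively compact punctured sphere in $W$ containing $L$. This reduces us to the case where $W$ is an open ball. By Corollary~\ref{flex}(1), we may assume $L\subset U=\Int\Delta$ and $\Delta\subset W$, where $\Delta$ is the positive orthant.

Fix $1\ne a\in G(U)$. It displaces some ball, and any two elements of $G(U)$ can be simultaneously conjugated into that ball. So the normal closure of $a$ in $G(U)$ contains the commutator subgroup, as in \cite{Eps}. The abelianization of $G(U)$ is finitely generated by Theorem~\ref{homology}. It therefore suffices to find a finitely generated $H\subset G(W)$ containing all $G(U)$-conjugates of $a$.

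Let $\{1,2,3,4\}=I\sqcup\{p\}\sqcup J$ with $I\ne\emptyset$. Let $\sigma_0$ be the face of $\Delta$ spanned by $e_p$ and the $e_i$, $i\in I$. Put $\nu(y)=\max(0,-y_p)+\sum_{j\in J}|y_j|$, and define elements of $G$ by
\[
h(y)=y+\max\Bigl(0,\min_{i\in I}y_i\Bigr)e_p,\qquad z(y)=y+\nu(y)\sum_{i\in I}e_i .
\]
Then $h_m=z^mhz^{-m}$ is supported in the ball
\[
Q_m=\{y:\ y_i\ge m\nu(y)\text{ for }i\in I\}.
\]
These balls decrease to $\sigma_0$, and $h_m=h$ on $\sigma_0$. Fix $m_0$ with $Q_{m_0}\subset W$.

Let $H$ be generated by $a$ and the following elements of $G(W)$:
\begin{enumerate}
\item for each partition as above, $h_{m_0}$ and an element agreeing with $z$ on $Q_{m_0}$;
\item for each elementary matrix $1+E_{ij}$, an element agreeing with it near $\Delta$;
\item the set $F'$ given by Theorem~\ref{local} for $k=0$ and the stage $(\Delta,\{1\})$, with $M\subset W$.
\end{enumerate}
By (1), $H$ contains all $h_m$ with $m\ge m_0$. By (2), every product of the matrices $1+E_{ij}$ agrees near $\Delta$ with an element of $H$. By (3), every germ of an element of $G(U)$ is a germ of an element of $H$.

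Fix $g\in G(U)$, and call $u\in H$ \emph{good} if $gug^{-1}\in H$. The good elements form a subgroup. By (3) and compactness, there is $\delta>0$ such that every $u\in H$ with support of diameter less than $\delta$ is good. We will find a good $n$ such that $n(\Delta)$ has diameter less than $\delta$. Then $nan^{-1}$ is good, so $a$ is good, as required.

By \cite{DP}, repeated stellar subdivision of edges at the sum of their generators gives a triangulation $\Sigma$ of $\Delta$ refining any given rational one. Choose it with simplices of diameter less than $\delta$. Its maximal simplices have the form $\gamma\Delta$, with $\gamma$ a product of the matrices $1+E_{ij}$. It is shellable, so it collapses to a vertex. By composing along the collapse, it suffices to prove the following: for an elementary collapse $K\searrow K'$ of subcomplexes and a neighbourhood $O$ of $K'$, some good element carries $K$ into $O$.

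Say the collapse removes $\sigma=v*\tau$ and its free face $\tau$. Choose $\gamma\Delta\supset\sigma$, and let $I$ and $p$ correspond to $\tau$ and $v$. For large $m$, the element $u=\gamma h_m\gamma^{-1}$ lies in $H$ and is good.

Let $\rho$ be a cone of $K'$, written in the coordinates of $\gamma\Delta$. It does not contain $\tau$, so some $y_i$ with $i\in I$ vanishes on $\rho\cap\sigma_0$. On $\rho$, the distance to $\rho\cap\sigma_0$ is at most a constant times the distance to $\sigma_0$, because both cones are polyhedral. So $y_i\le C\nu(y)$ on $\rho\cap Q_0$ for some $C$, and $\rho$ misses $\Int Q_m$ for $m\ge C$. Thus $u$ fixes $K'$ for large $m$. Finally,
\[
h^r(\sigma_0)=\Bigl\{y\in\sigma_0:\ y_p\ge r\min_{i\in I}y_i\Bigr\},
\]
so the sets $u^r(\sigma)$ decrease to $v*\partial\tau\subset K'$. A high power of $u$ therefore carries $K$ into $O$.
\end{proof}

\section{Higher Finiteness Properties}\label{sec:fin}

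We complete the induction by combining Theorems~\ref{local} and~\ref{homology}. Simplicial chains are taken to be ordered.

\subsection{Triviality of the action}

\begin{prop}\label{central}
Let $k\ge1$, and assume $\mathrm P_i$ for all $i<k$ and all punctured spheres. For each stage $(L,F)$ in a punctured sphere $W$, there is a larger stage in which the image of $H_k(E(L,F))$ is fixed pointwise by $G(L)$.
\end{prop}

\begin{proof}
Choose a punctured sphere $W'\supset L$ with closure $L^+\subset W$, and choose $M\subset W$ with $L^+\subset\Int M$. Theorem~\ref{local} for $(L^+,F)$ gives complexes $E_x=E_x(M,F',\varepsilon)$ for $x\in L^+$.

A \emph{scale} is a triple $t=(r,L_t,F_t)$, where $r>0$ and $(L_t,F_t)$ is a stage in $W$ containing $(M,F')$. A scale increases when its stage grows and $r$ shrinks. For $g\in G(M)$ and $y=g^{-1}x$, put
\[
\Lambda_t(g)=G(L_t\smallsetminus B(y,r)).
\]
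Let $\Xi_t(g)$ be the full subcomplex of $E(L_t,F_t)$ on $g\Lambda_t(g)F_t$. We claim that for each $t$ there is a larger scale $t'$, independent of $x$ and $g$, such that:
\begin{itemize}
\item[(a)] if $g,g'$ are adjacent in $E_x$, then $\Xi_t(g)\subset\Xi_{t'}(g')$;
\item[(b)] every cycle of $\Xi_t(g)$ is homologous in $\Xi_{t'}(g)$ to one with vertices in $g\Lambda_t(g)$;
\item[(c)] the map $\widetilde H_i(\Xi_t(g))\to\widetilde H_i(\Xi_{t'}(g))$ is zero for $i<k$.
\end{itemize}

For (a), write $g=g'f\mu$, with $f\in F'$ and $\mu$ the identity on $B(y,\varepsilon)$. Then
\[
g\lambda f_1=g'(f\mu\lambda f^{-1})ff_1 .
\]
For $\lambda\in\Lambda_t(g)$, the bracketed element is the identity on a ball of definite radius around $f(y)=g'^{-1}x$.

For (b), write each vertex as $g\lambda f_1$ and send it to $g\lambda$. This map is contiguous to the inclusion once $F_t$ is replaced by $F_t^3$.

For (c), cover $M$ by the interiors of finitely many rational balls $N\subset W$ of diameter less than $r/2$. Every $y\in M$ lies at a definite depth in one of them. Then $\Lambda_t(g)$ is supported in the compact set of points of $L_t$ at distance at least $r/2$ from $N$. Now apply (b) and $\mathrm P_i(W\smallsetminus N)$.

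By (a) and (c), induction on $d$ gives scales $t_0\le\dots\le t_{k+1}$ and a chain map $\Phi$ on the chains of $E_x$ in degrees at most $k$, such that $\Phi(g_0,\dots,g_d)$ is a chain in $\Xi_{t_d}(g_0)$. We may take $\Phi$ to be the identity on vertices and on $E(L,F)$.

Let $\alpha$ be a $k$-cycle of $E(L,F)$. It bounds in $E_x$. Applying $\Phi$ to the boundaries of the simplices of a filling writes $\alpha$ as a finite sum of cycles, each in some $\Xi_{t_{k+1}}(g)$. By (b), at a scale $t$ independent of $\alpha$ and $x$, the cycle $\alpha$ is homologous to a finite sum $\sum\alpha_g$, where $\alpha_g$ has its vertices in $g\Lambda_t(g)$.

Choose finitely many pairs of rational balls $N_1\subset\Int N_2$ in $W$, with $N_2$ of diameter less than $r$, such that the interiors of the $N_1$ cover $M$. By Proposition~\ref{P0}, each $G(N_1)$ lies in the group generated by a finite symmetric subset of $G(N_2)$. Let $S$ be the union of these subsets and $\{1\}$. From now on we work in a stage containing $(L_t,F_t)$ and $F_tS$.

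For each $g$ in the sum, choose a pair with $g^{-1}x\in\Int N_1$. Let $s\in G(L^+)$ be supported so near $x$ that each $s_g=g^{-1}sg$ lies in the corresponding $G(N_1)$. Since $G(N_2)$ commutes with $\Lambda_t(g)$, we have $s\alpha_g=\alpha_gs_g$. For the same reason, if $w\in G(N_2)$ and $u\in S\cap G(N_2)$, then the prism between $\alpha_gw$ and $\alpha_gwu$ has all its steps in $F_tS$. Writing $s_g$ as a word in such elements $u$, we see that $s\alpha_g$ is homologous to $\alpha_g$.

So every $x\in L^+$ has a neighbourhood such that the elements of $G(L^+)$ supported in it fix the class of $\alpha$. Add to our stage the boundary twists of $W'$, chosen with support off $L$, and their products with $F$. The twists commute with $G(L)$, so the prism argument shows that they also fix the class. By Corollary~\ref{flex}(2), it is fixed by $G(W')\supset G(L)$. The final stage does not depend on $\alpha$.
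\end{proof}

\subsection{Conclusion of the induction}

\begin{prop}\label{allk}
The statement $\mathrm P_k(W)$ holds for every $k\ge0$ and every punctured sphere $W$.
\end{prop}

\begin{proof}
The case $k=0$ is Proposition~\ref{P0}. Let $k\ge1$ and assume the statement in lower degrees. For a stage $(L,F)$, let $C$ be the chain complex of $E(L,F)$. It consists of finitely generated free $\bZ G(L)$-modules. Let $\overline C$ be its complex of coinvariants, and let $\mathbf H_*$ be the hyperhomology of $G(L)$ with coefficients in the augmented complex. There is an exact sequence
\[
H_{k+1}(\overline C)\to H_{k+1}(G(L))\to\mathbf H_k\to H_k(\overline C)\to H_k(G(L)).
\]
For fixed $L$, the direct limit of $H_*(\overline C)$ over $F$ is $H_*(G(L))$.

The kernel of the last map is finitely generated and dies in this limit, so these kernels form an essentially zero system. Take $L\subset W'\subset L^+$ as in the previous proof. By Theorem~\ref{homology} for $W'$, the image of $H_{k+1}(G(L))$ in $H_{k+1}(G(L^+))$ is finitely generated. So the cokernels of the first map also form an essentially zero system. Hence $\mathbf H_k$ is essentially zero.

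In the spectral sequence
\[
H_p\bigl(G(L);\widetilde H_q(E(L,F))\bigr)\Longrightarrow\mathbf H_{p+q},
\]
the terms with $q<k$ are essentially zero by assumption. It follows that the coinvariants $H_k(E(L,F))_{G(L)}$ are essentially zero.

Thus each stage has a larger one $(L_1,F_1)$ in which every one of its classes becomes a sum of terms $(g-1)\beta$, with $g\in G(L_1)$ and $\beta\in H_k(E(L_1,F_1))$. By Proposition~\ref{central}, all such terms vanish in a single further stage.
\end{proof}

The complexes $E(S^3,F)$ exhaust the full simplex on $G$. The group $G$ acts on each of them with finite stabilizers and finitely many orbits of simplices. In this situation, Brown's criterion \cite[Theorem 2.2]{Bro} says that $G$ is of type $\FP_\infty$ if and only if their reduced homology is essentially zero in every degree. This is Proposition~\ref{allk} for $W=S^3$. Since $G$ has index two in $\PIP(S^3)$, we arrive at the result announced in the introduction.

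\begin{thm}\label{main}
The group $\PIP(S^3)$ is of type $\FP_\infty$. Equivalently, the automorphism group of the free abelian lattice-ordered group on four generators is of type $\FP_\infty$.
\end{thm}

\begin{thebibliography}{FMWZ13}

\bibitem[Ale30]{Ale} J.~W. Alexander. The combinatorial theory of complexes. \emph{Ann. of Math. (2)}, 31:292--320, 1930.

\bibitem[Bat23]{Bat} V.~V. Batyrev. Canonical models of toric hypersurfaces. \emph{Algebr. Geom.}, 10:394--431, 2023.

\bibitem[BB97]{BB} M.~Bestvina and N.~Brady. Morse theory and finiteness properties of groups. \emph{Invent. Math.}, 129:445--470, 1997.

\bibitem[Bey77]{Bey} W.~M. Beynon. Applications of duality in the theory of finitely generated lattice-ordered abelian groups. \emph{Canad. J. Math.}, 29:243--254, 1977.

\bibitem[BF19]{BF} J.~Belk and B.~Forrest. Rearrangement groups of fractals. \emph{Trans. Amer. Math. Soc.}, 372:4509--4552, 2019.

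\bibitem[BG84]{BG} K.~S. Brown and R.~Geoghegan. An infinite-dimensional torsion-free $\FP_\infty$ group. \emph{Invent. Math.}, 77:367--381, 1984.

\bibitem[BK72]{BK} A.~K. Bousfield and D.~M. Kan. \emph{Homotopy limits, completions and localizations}. Lecture Notes in Math. 304, Springer, 1972.

\bibitem[Bri04]{Bri} M.~G. Brin. Higher dimensional Thompson groups. \emph{Geom. Dedicata}, 108:163--192, 2004.

\bibitem[Bro87]{Bro} K.~S. Brown. Finiteness properties of groups. \emph{J. Pure Appl. Algebra}, 44:45--75, 1987.

\bibitem[CFP96]{CFP} J.~W. Cannon, W.~J. Floyd, and W.~R. Parry. Introductory notes on Richard Thompson's groups. \emph{Enseign. Math. (2)}, 42:215--256, 1996.

\bibitem[DL97]{DL} M.~Deza and M.~Laurent. \emph{Geometry of cuts and metrics}. Springer, 1997.

\bibitem[DP85]{DP} C.~De~Concini and C.~Procesi. Complete symmetric varieties II. In \emph{Algebraic groups and related topics}, Adv. Stud. Pure Math. 6, pages 481--513, 1985.

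\bibitem[EK71]{EK} R.~D. Edwards and R.~C. Kirby. Deformations of spaces of imbeddings. \emph{Ann. of Math. (2)}, 93:63--88, 1971.

\bibitem[Eps70]{Eps} D.~B.~A. Epstein. The simplicity of certain groups of homeomorphisms. \emph{Compositio Math.}, 22:165--173, 1970.

\bibitem[Far26]{Far} D.~S. Farley. Finiteness properties of some groups of piecewise projective homeomorphisms. \emph{Algebr. Geom. Topol.}, 26:1395--1449, 2026.

\bibitem[FMWZ13]{FMWZ} M.~Fluch, M.~Marschler, S.~Witzel, and M.~Zaremsky. The Brin-Thompson groups $sV$ are of type $\mathrm F_\infty$. \emph{Pacific J. Math.}, 266:283--295, 2013.

\bibitem[Gre87]{Gre} P.~Greenberg. Classifying spaces for foliations with isolated singularities. \emph{Trans. Amer. Math. Soc.}, 304:417--429, 1987.

\bibitem[GS87]{GS} \'E.~Ghys and V.~Sergiescu. Sur un groupe remarquable de diff\'eomorphismes du cercle. \emph{Comment. Math. Helv.}, 62:185--239, 1987.

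\bibitem[Hat83]{Hat} A.~E. Hatcher. A proof of the Smale conjecture, $\mathrm{Diff}(S^3)\simeq O(4)$. \emph{Ann. of Math. (2)}, 117:553--607, 1983.

\bibitem[KL88]{KL} R.~Kannan and L.~Lov\'asz. Covering minima and lattice-point-free convex bodies. \emph{Ann. of Math. (2)}, 128:577--602, 1988.

\bibitem[Kup19]{Kup} A.~Kupers. Some finiteness results for groups of automorphisms of manifolds. \emph{Geom. Topol.}, 23:2277--2333, 2019.

\bibitem[Lur17]{Lur} J.~Lurie. \emph{Higher algebra}. 2017.

\bibitem[McD80]{McD} D.~McDuff. The homology of some groups of diffeomorphisms. \emph{Comment. Math. Helv.}, 55:97--129, 1980.

\bibitem[Moi77]{Moi} E.~E. Moise. \emph{Geometric topology in dimensions 2 and 3}. Springer, 1977.

\bibitem[MS76]{MS} D.~McDuff and G.~Segal. Homology fibrations and the ``group-completion'' theorem. \emph{Invent. Math.}, 31:279--284, 1976.

\bibitem[Seg78]{Seg} G.~Segal. Classifying spaces related to foliations. \emph{Topology}, 17:367--382, 1978.

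\bibitem[Thu74]{Thu} W.~Thurston. Foliations and groups of diffeomorphisms. \emph{Bull. Amer. Math. Soc.}, 80:304--307, 1974.

\end{thebibliography}

\end{document}
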